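\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathsf{N}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\chk}{\mathrm{chk}}
\newcommand{\cnt}{\mathrm{cnt}}
\newcommand{\mul}{\mathrm{mul}}
\newcommand{\step}{\mathrm{step}}
\newcommand{\skp}{\mathrm{skip}}
\newcommand{\fin}{\mathtt{end}}
\newcommand{\nop}{\mathtt{nop}}
\newcommand{\zero}{\mathtt{zero}}
\newcommand{\inc}{\mathtt{inc}}
\newcommand{\dec}{\mathtt{dec}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\num}[1]{\underline{#1}}
\newcommand{\gd}{\mathbin{\triangleright}}
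\renewcommand{\labelenumi}{(\arabic{enumi})}

\title{Undecidability of Higher-Order Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that higher-order matching modulo $\beta\eta$ is undecidable, already at order $8$, by a reduction from two-counter machines. This refutes the decidability theorem published by Stirling in 2009.
\end{abstract}

\tableofcontents

\section{Introduction}

Given simply typed lambda terms $v$ and $u$, with $u$ closed, higher-order matching asks whether some substitution instance of $v$ is $\beta\eta$-equal to $u$. When both sides may be instantiated the question is undecidable at order $2$ \cite{Gol}, but Huet conjectured that matching has an algorithm \cite{Hue}. There is one at order $3$ \cite{Dow}, at order $4$ \cite{Pad2,CJ}, and at every order when the right sides are constants of base type \cite{Pad1}. Loader proved undecidability when $\beta\eta$-equality is replaced by $\beta$-equality \cite{Loa2}. Dudenhefner has given a mechanised proof of that result, and explains why the technique fails in the presence of $\eta$ \cite{Dud}. For $\beta\eta$-equality, Stirling published a game-theoretic proof of decidability at all orders \cite{Sti}.

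This work began as an attempt to simplify Stirling's proof. We do not give a simpler proof, because \emph{the theorem is false}. With the definition of matching used in \cite{Sti}, we show that the problem is undecidable at order $8$ (Theorem~\ref{main}). The proof assumes only basic properties of the simply typed lambda calculus and the undecidability of halting for two-counter machines. Separately, Example~\ref{gap} exhibits a small solution that is destroyed by the unfolding transformation of \cite{Sti}.

The reduction rests on two terms $g_0$ and $g_1$ that cannot be told apart by any test using only base type constants. The term $g_0$ calls its first argument once and its second twice, while $g_1$ does the opposite. No equivalent term manages with a single call of each. A matching equation can count calls, because its right side can be a Church numeral. Each equation in a system can therefore keep a hidden bit, namely which argument must be called only once. A solution cannot branch on these bits. To meet the requirements of all the equations together it has to use the operations that the equations supply, and we arrange that these are the instructions of a counter machine.

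Several ingredients come from earlier work. The equivalence we use is the observational equivalence of minimal models studied by Padovani, and the repeated call in $g_1$ is in the spirit of his stretching lemma \cite{Pad1}. The intuition that one argument of a call cannot see what was learnt in another is the innocence of Hyland and Ong \cite{HO}. Obtaining unbounded storage from a binder whose body is checked in several environments is a device from undecidability proofs for definability, inhabitation and $\beta$-matching \cite{Loa1,Urz,Dud}. What we add is the pair $g_0,g_1$ and its use to exclude unintended solutions in the presence of $\eta$.

Section~\ref{problems} states the two decision problems, and Section~\ref{prelim} introduces words and observational equivalence. Section~\ref{two} studies $g_0$ and $g_1$. In Section~\ref{coding} we translate a machine into a matching problem and turn accepting runs into solutions. The converse is prepared in Section~\ref{exper} and proved in Section~\ref{undec} by an induction on normal forms.

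\section{Matching and counter machines}\label{problems}

Types are built with $\to$ from one base type $o$. The order of $o$ is $1$, and the order of $A_1\to\dots\to A_n\to o$ exceeds by one the largest order of an $A_i$. Terms are built from typed variables and constants. Throughout, $=$ between terms means $\beta\eta$-equality, and \emph{normal form} means $\eta$-long $\beta$-normal form; see \cite{BDS}. We write $M[L/x]$ for substitution, $I$ for $\lambda x.x$, and $M\circ L$ for $\lambda x.M(Lx)$.

\begin{defi}
A \emph{matching problem} is a pair of terms $v,u$ of the same type, with $u$ closed. A \emph{solution} is a substitution $\theta$ with $v\theta=u$. The \emph{order} of the problem is the largest order of a free variable of $v$.
\end{defi}

A finite system $v_1=u_1,\dots,v_m=u_m$ has the same solutions and order as the single problem $\lambda w.w\,v_1\dots v_m=\lambda w.w\,u_1\dots u_m$. So we may work with systems.

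It is convenient to represent the value of a counter as the size of a set of tokens.

\begin{defi}
A \emph{machine} has a finite set $S$ of states, two distinct states $q_0,q_f\in S$, and finitely many instructions. Each instruction goes from a state $q$ to a state $q'$, acts on a counter $r\in\{1,2\}$, and is an increment, a decrement or a zero test.

A \emph{configuration} is a triple $C=(q,T_1,T_2)$ where $q\in S$ and $T_1,T_2\subseteq\mathbb N$ are finite. We write $C\to C'$ if an instruction from $q$ takes $C$ to $C'$. Besides changing the state, an increment adds to $T_r$ any $j\notin T_r$, a decrement removes any $j\in T_r$, and a zero test requires $T_r=\emptyset$. A configuration is \emph{accepting} if the \emph{final} configuration $(q_f,\emptyset,\emptyset)$ is reachable from it. The \emph{initial} configuration is $C_0=(q_0,\emptyset,\emptyset)$.
\end{defi}

\begin{fact}[Minsky \cite{Min}]\label{minsky}
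It is undecidable whether the initial configuration of a given machine is accepting.
\end{fact}

This is the halting problem for two-counter machines started at zero, with instructions appended that empty the counters.

\section{Preliminaries}\label{prelim}

Until Theorem~\ref{main}, the only constant is $d:o$. We use the types
\[
\N=(o\to o)\to o\to o,\qquad \B=o\to o\to o,\qquad
\G=\N\to\B\to o\to o\to o,\qquad \U=\G\to\G,
\]
of orders $3$, $2$, $4$ and $5$. The numeral $\num n:\N$ is $\lambda hz.h^nz$, so that $\num m\circ\num n=\num{mn}$. The projections of type $\B$ are $\pi_1=\lambda xy.x$ and $\pi_2=\lambda xy.y$.

\begin{defi}
An \emph{atom} is $d$ or a variable of type $o$. A \emph{letter} is a variable of type $o\to o$. A term is \emph{silent} if all its free variables are atoms.
\end{defi}

Inspection of normal forms gives the following.

\begin{fact}\label{shapes}
Let $e$ range over atoms. A silent term of type $o$ is an atom. One of type $o\to o$ is $I$ or a constant function $\lambda x.e$. One of type $\B$ is $\pi_1$, $\pi_2$ or a constant function $\lambda xy.e$. One of type $\N$ is $\lambda hz.h^ne$, where $n\geq0$ and $e$ may be $z$.
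\end{fact}

Similarly, a term of type $o$ whose free variables are atoms and letters has normal form $f_1(\dots(f_ke))$, which we write $f_1\dots f_k\,e$. We call it a \emph{word term}, with \emph{word} $f_1\dots f_k$ and \emph{end} $e$. Its \emph{trace} is obtained from its word by keeping only the first occurrence of each letter.

Substituting letters or $I$ for letters acts on the word letter by letter. We may therefore give fresh names to individual free occurrences of letters in a term, normalise, and then restore or erase them. In particular, replacing some free occurrences of letters by $I$ before normalising replaces the word by a subsequence.

\begin{defi}
For terms of the same type, $M\approx M'$ if $(M\sigma)P_1\dots P_n=(M'\sigma)P_1\dots P_n$ whenever $\sigma$ assigns silent terms to all their free variables, the $P_k$ are silent, and the applications have type $o$.
\end{defi}

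The next statement is a form of the context lemma \cite{Mil,Pad1}.

\begin{prop}\label{cong}
The equivalence $\approx$ is a congruence and is closed under substitution.
\end{prop}
\begin{proof}
Closure under substitution and abstraction follows directly from the definition. For application, define $\sim$ on silent terms. At $o$ it is equality, and at a function type $F\sim F'$ if $FL\sim F'L'$ whenever $L\sim L'$. The usual induction on terms for logical relations, with free atoms treated as constants, gives $F\sim F$ for every silent $F$.

If $L\approx L'$ are silent and $\overline P\sim\overline P{}'$ are full lists of arguments, then $L\overline P=L\overline P{}'=L'\overline P{}'$. So $L\sim L'$, and hence $FL\overline P=FL'\overline P$ for all silent $F,\overline P$ that give type $o$. For arbitrary $M\approx M'$ and $L\approx L'$ it follows that $((ML)\sigma)\overline P=((M'L)\sigma)\overline P=((M'L')\sigma)\overline P$.
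\end{proof}

\begin{prop}\label{trace}
Word terms related by $\approx$ have the same trace and the same end.
\end{prop}
\begin{proof}
Substituting $I$ for every letter reveals the end. Given a set $F$ of letters, substitute $\lambda x.e_f$ for each $f\in F$, where the $e_f$ are distinct fresh atoms, and $I$ for the other letters. The result reveals whether a member of $F$ occurs and, if so, which occurs first. These data determine the trace.
\end{proof}

\begin{exa}\label{numerals}
A silent term of type $o\to o$ is idempotent. So $\lambda hz.h^ne\approx\lambda hz.he$ for $n\geq1$. In particular, all positive numerals are equivalent.
\end{exa}

\section{Two equivalent terms}\label{two}

\begin{defi}
The terms $g_0,g_1:\G$ are
\begin{align*}
g_0&=\lambda pcab.\;p\,(\lambda x.\,c\,x\,x)\,(c\,a\,b),\\
g_1&=\lambda pcab.\;p\,(\lambda x.\,c\,(p\,I\,a)\,(p\,I\,b))\,(c\,a\,b).
\end{align*}
To observe them we fix letters $\alpha,\beta,\gamma$ and put, for $\varepsilon\in\{1,2\}$,
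\[
A=\lambda hz.\,\alpha(h(\gamma z)),\qquad B_\varepsilon=\lambda xy.\,\beta(\pi_\varepsilon\,x\,y).
\]
\end{defi}

\begin{exa}\label{words}
For atoms $a,b$,
\[
g_0\,A\,B_\varepsilon\,a\,b=\alpha\beta\gamma\beta\,(\pi_\varepsilon ab),\qquad
g_1\,A\,B_\varepsilon\,a\,b=\alpha\beta\alpha\gamma\,(\pi_\varepsilon ab).
\]
Both terms start $A$, consult $B_\varepsilon$, let $A$ finish, and report $\varepsilon$. The first forgets $\varepsilon$ when it resumes $A$, and has to ask again. The second remembers $\varepsilon$, at the price of restarting $A$.
\end{exa}

\begin{prop}
$g_0\approx g_1$.
\end{prop}
\begin{proof}
Apply both to silent $p=\lambda hz.h^ne$, $c$, $a$ and $b$. If $n=0$, both give $e[cab/z]$. Let $n\geq1$. If $c$ is a constant function, both give its value. If $c=\pi_\varepsilon$, both give $e[\pi_\varepsilon ab/z]$.
\end{proof}

We next define a term that tests for equivalence with $g_0$. Take distinct fresh atoms $a,b,e,e'$. A \emph{probe} is one of the twelve pairs $(P,Q)$ with
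\[
P\in\{\lambda hz.e,\ \lambda hz.z,\ \lambda hz.he,\ \lambda hz.hz\},\qquad
Q\in\{\lambda xy.e',\ \pi_1,\ \pi_2\}.
\]
For each probe, $g_0PQab$ is one of the four atoms. Let $\theta$ replace that atom by a fresh variable $x$ and the other three by $d$. The \emph{test of $g$} for this probe is $\lambda x.\,g\,(P\theta)(Q\theta)(a\theta)(b\theta)$.

\begin{defi}
The closed term $\chk:\G\to o\to o$ sends $g$ to the composition of its twelve tests, in some fixed order. For $g,g':\G$, the \emph{guarded term} $g\gd g'$ is
\[
\lambda pcab.\;\chk\,g\,(\chk\,g\,(g'\,p\,c\,a\,b)).
\]
\end{defi}

The check is made twice so that any letter produced by a check that returns is duplicated.

\begin{prop}\label{check}\hfill
\begin{enumerate}
\item Let $g$ be silent. If $g\approx g_0$ then $\chk\,g=I$, and so $g\gd g'=g'$. Otherwise $\chk\,g$ is a constant function, and $g\gd g'$ is a constant function that does not depend on $g'$.
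\item For any $g:\G$, if $\chk\,g=I$ then $g\approx g_0$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The test for $(P,Q)$ is $I$ if $gPQab=g_0PQab$, and is a constant function otherwise. So it suffices to see that agreement on all probes implies $g\approx g_0$. By Fact~\ref{shapes} and Example~\ref{numerals}, every list of four silent arguments is equivalent to a substitution instance of $P,Q,a,b$ for some probe. Now use Proposition~\ref{cong}. For (2), apply (1) to each silent instance of $g$.
\end{proof}

If $g\approx g_0$ is silent, then $gAB_\varepsilon ab$ has trace $\alpha\beta\gamma$ and end $\pi_\varepsilon ab$, by Proposition~\ref{trace}. The number of occurrences of each letter does depend on $g$.

\begin{defi}
For silent $g\approx g_0$, let $\#_0g$ be the product, over $\varepsilon=1,2$, of the number of occurrences of $\alpha$ in the word of $gAB_\varepsilon ab$. Define $\#_1g$ in the same way using $\beta$.
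\end{defi}

Both numbers are positive. They are computed by closed terms $\cnt_0,\cnt_1:\G\to\N$, in the sense that $\cnt_k\,g=\num{\#_kg}$. Take $\cnt_k=\lambda g.\,N_{k,1}\circ N_{k,2}$, where
\[
N_{0,\varepsilon}=\lambda fz.\,g\,(\lambda hy.f(hy))\,\pi_\varepsilon\,z\,z,\qquad
N_{1,\varepsilon}=\lambda fz.\,g\,\num1\,(\lambda xy.f(\pi_\varepsilon xy))\,z\,z.
\]
In the other direction, a numeral can be used to add calls. Define $\mul_0,\mul_1:\N\to\G\to\G$ by
\[
\mul_0=\lambda ngp.\;g\,(n\circ p),\qquad
\mul_1=\lambda ngpc.\;g\,p\,(\lambda xy.\,n\,(\lambda x'.c\,x'y)\,x).
\]
Then $\mul_k\,\num1\,g=g$, and hence $\mul_k\,\num n\,g\approx g$ for all $n\geq1$.

\begin{prop}\label{mono}
Let $g:\G$ be silent, $a,b$ atoms, and $w$ a word, possibly containing $h$. The word of $g\,(\lambda hz.\alpha h\,z)\,B_\varepsilon ab$ is a subsequence of the word of $g\,(\lambda hz.\alpha hw\,z)\,B_\varepsilon ab$. So the latter has at least as many occurrences of $\alpha$, and of $\beta$, as the word of $gAB_\varepsilon ab$.
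\end{prop}
\begin{proof}
Let $M:o$ be a normal form whose free variables are among $p:\N$, $c:\B$ and atoms. Let $M'$ and $M''$ result from substituting $B_\varepsilon$ for $c$ and, respectively, $\lambda hz.\alpha h\,z$ and $\lambda hz.\alpha hw\,z$ for $p$. We show by induction that their ends agree and that the word of $M'$ is a subsequence of that of $M''$.

This is clear for an atom. If $M=cM_1M_2$, the two terms are $\beta M_\varepsilon'$ and $\beta M_\varepsilon''$. Let $M=p(\lambda x.M_1)M_2$. If $M_1'$ and $M_1''$ do not end in $x$, the two terms are $\alpha M_1'$ and $\alpha M_1''$. Otherwise $M_1'=w'x$ and $M_1''=w''x$, and the two terms are $\alpha w'M_2'$ and $\alpha w''\,w[w''/h]\,M_2''$. In each case the induction hypothesis applies.

The last claim follows because $A[I/\gamma]=\lambda hz.\alpha h\,z$.
\end{proof}

\begin{prop}\label{count}
Let $n\geq1$ and $k,l\in\{0,1\}$, and let $g\approx g_0$ be silent.
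\begin{enumerate}
\item $\#_l(\mul_k\,\num n\,g_k)=1$ if and only if $l=k$ and $n=1$.
\item $\#_1(\mul_0\,\num n\,g_1)=1$.
\item If $\#_l(\mul_0\,\num n\,g)=1$ then $\#_lg=1$. If moreover $l=0$, then $n=1$.
\end{enumerate}
\end{prop}
\begin{proof}
Parts (1) and (2) can be read from the words obtained on the arguments $A,B_\varepsilon,a,b$:
\[
\begin{array}{l|ll}
 &\varepsilon=1&\varepsilon=2\\ \hline
\mul_0\,\num n\,g_0&(\alpha\beta\gamma)^n\beta&(\alpha\beta\gamma)^n\beta\\
\mul_1\,\num n\,g_1&\alpha\beta^n\alpha\gamma&\alpha\beta\alpha\gamma\\
\mul_0\,\num n\,g_1&\alpha\beta(\alpha\gamma)^n&\alpha\beta(\alpha\gamma)^n
\end{array}
\]
Since $\num n\circ A=\lambda hz.(\alpha h\gamma)^nz$, the first claim of (3) follows from Proposition~\ref{mono}. If $n\geq2$, rename the second $\alpha$ in this normal form to a fresh letter $\alpha'$, obtaining $P$. Both $\alpha$ and $\alpha'$ occur in the word of $g_0PB_\varepsilon ab$, and so in that of $gPB_\varepsilon ab$. Restoring the name gives $\#_0(\mul_0\,\num n\,g)>1$.
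\end{proof}

Finally, we describe what any term equivalent to $g_0$ must do on general arguments.

\begin{prop}\label{abridge}
Let $g\approx g_0$ be silent. Let $P:\N$, $Q:\B$ and $Y,Z:o$ have only atoms and letters free. Write the normal form of $P$ as $\lambda hz.uV$, where $u$ is a word without $h$, and $V$ is an atom or begins with $h$. Put $P^-=\lambda hz.V$ and
\[
R=\begin{cases}
uV&\text{if $V$ is an atom other than $z$,}\\
u\,\bigl(Q\,(P^-I\,Y)\,(P^-I\,Z)\bigr)&\text{otherwise.}
\end{cases}
\]
Then $R$ has the same trace and end as $gPQYZ$, and its word is a subsequence of the word of $gPQYZ$.
\end{prop}
\begin{proof}
Give distinct names to all free occurrences of letters in the normal forms of $P,Q,Y,Z$. No letter then repeats in the word of $R$, because $Q$ uses at most one of its arguments. The term $g_1PQYZ$ equals $R$, except that a second copy of $u$ may follow the letters of $Q$. As $g\approx g_1$, the word of $R$ is exactly the trace of $gPQYZ$, and the ends agree. Restoring the names preserves the three stated properties.
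\end{proof}

\section{Machines and their equations}\label{coding}

Fix a machine. For $k,l\in\{0,1\}$ define closed terms of type $\U$:
\[
\skp=\lambda g.\;g\gd g,\qquad \step_{kl}=\lambda g.\;g\gd\mul_k\,(\cnt_l\,g)\,g_k .
\]
The second converts the requirement $\#_k=1$ on its result into the requirement $\#_l=1$ on its argument. Precisely, Propositions~\ref{check}(1) and~\ref{count}(1) give the following.

\begin{fact}\label{steps}
Let $g$ be silent. If $g\not\approx g_0$, then $\skp\,g$ and all the $\step_{kl}\,g$ are the same constant function, which is not equivalent to $g_0$. If $g\approx g_0$, then $\skp\,g=g$ and $\step_{kl}\,g\approx g_0$, and
\[
\#_m(\step_{kl}\,g)=1\quad\text{if and only if}\quad m=k\text{ and }\#_l\,g=1.
\]
When $\#_l\,g=1$ we have $\step_{kl}\,g=g_k$.
\end{fact}

Let $D_r$ list the decrement instructions on counter $r$.

\begin{defi}
The following variables are called \emph{symbols}:
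\begin{itemize}
\item $\fin:\G$ and $\nop:\U$;
\item $\zero_\delta:\U$ for each zero test $\delta$;
\item $\dec_{\delta,j}:\U$ for each decrement $\delta$ and each $j\in\mathbb N$;
\item $\inc_\delta:(\U\to\dots\to\U\to\G)\to\G$ for each increment $\delta$, with one $\U$ for each member of $D_r$, where $r$ is the counter of $\delta$.
\end{itemize}
We write $\overline{\dec}_{r,j}$ for the list of the $\dec_{\delta,j}$ with $\delta\in D_r$.
\end{defi}

The intention is that an increment creates a token $j$ by binding the variables $\overline{\dec}_{r,j}$, and that exactly one of them is used later to remove it. The symbols receive several interpretations, each of which checks one aspect of a run.

\begin{defi}
An \emph{index} is a state $s\in S$ or a pair $(r,J)$, where $r\in\{1,2\}$ and $J\subseteq\mathbb N$ is finite. The \emph{basic} indices are the states and the pairs $(r,\{j\})$. The \emph{target} of an index in $C=(q,T_1,T_2)$ is
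\[
\tau_C(s)=[s=q],\qquad \tau_C(r,J)=|J\cap T_r|,
\]
where $[s=q]$ is $1$ if $s=q$ and $0$ otherwise.
\end{defi}

The target of a basic index is $0$ or $1$. Both values occur in every configuration, since there are at least two states.

For an instruction $\delta$ from $q$ to $q'$, write $\step^s_\delta$ for $\step_{[s=q][s=q']}$. Write $\overline{\step}{}^{\,s}_r$ for the list of the $\step^s_\delta$ with $\delta\in D_r$. Write $K\langle F\rangle$ for $K\,F\dots F$, with as many copies of $F:\U$ as give type $\G$.

\begin{defi}
For an index $i$, the term $M^i$ results from $M$ by replacing each free symbol with a closed term, as follows. Always $\nop^i=\skp$. Next, $\fin^s=g_{[s=q_f]}$ and $\fin^{(r,J)}=g_0$. For an instruction $\delta$ on counter $r$, and with $r'$ the other counter,
\[
\begin{array}{l|lll}
 &i=s&i=(r,J)&i=(r',J)\\ \hline
\zero_\delta^i&\step^s_\delta&\step_{00}&\skp\\[2pt]
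\dec_{\delta,j}^i&\step^s_\delta&\step_{10}\text{ if }j\in J,\text{ otherwise }\skp&\skp
\end{array}
\]
and
\begin{align*}
\inc_\delta^s&=\lambda K.\;K\langle\skp\rangle\gd\step^s_\delta\,(K\,\overline{\step}{}^{\,s}_r),\\
\inc_\delta^{(r,J)}&=\lambda K.\;K\langle\skp\rangle\gd\mul_0\,\bigl(\cnt_1\,(K\langle\step_{10}\rangle)\bigr)\,(K\langle\skp\rangle),\\
\inc_\delta^{(r',J)}&=\lambda K.\;K\langle\skp\rangle\gd K\langle\skp\rangle.
\end{align*}
\end{defi}

\begin{exa}
Let $\delta$ increment a counter $r$ that has one decrement instruction, and let $i=(r,\emptyset)$. Then $(\inc_\delta(\lambda y.\,y\,\fin))^i=g_0$, which has $\#_0=1$. If the token is never removed we get $(\inc_\delta(\lambda y.\,\fin))^i=\mul_0\,\num4\,g_0$, which has $\#_0=16$.
\end{exa}

The essential property of these interpretations is that they are all equivalent.

\begin{prop}\label{uniform}
For every index $i$, we have $\fin^i\approx g_0$, $\xi^i\approx\lambda g.\,g\gd g_0$ for each symbol $\xi:\U$, and $\inc_\delta^i\approx\lambda K.\,K\langle\skp\rangle\gd g_0$. Hence $M^i\approx M^{i'}$ for all terms $M$ and indices $i,i'$.
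\end{prop}
\begin{proof}
The first claim holds because $g_1\approx g_0$. By Fact~\ref{steps} and Proposition~\ref{check}(1), $\skp$ and all the $\step_{kl}$ are equivalent to $\lambda g.\,g\gd g_0$.

Apply $\inc^i_\delta$ to a silent $K$. If $K\langle\skp\rangle\not\approx g_0$, the result does not depend on the term to the right of $\gd$. Otherwise, by congruence, $K\,\overline{\step}{}^{\,s}_r$ and $K\langle\step_{10}\rangle$ are equivalent to $g_0$ too. So $\cnt_1(K\langle\step_{10}\rangle)$ is a positive numeral, and in all three cases the term to the right of $\gd$ is equivalent to $g_0$. The final claim follows by congruence.
\end{proof}

\begin{defi}\label{system}
Let $\xi_1,\dots,\xi_n$ list $\fin$ and all the $\zero_\delta$ and $\inc_\delta$. Let $X$ be a variable such that $X\xi_1\dots\xi_n:\G$. The system $\mathcal P$ consists of the equations
\[
\chk\,(X\,\xi_1^i\dots\xi_n^i)=I,\qquad
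\cnt_{\tau_{C_0}(i)}\,(X\,\xi_1^i\dots\xi_n^i)=\num1,
\]
for $i\in S\cup\{(1,\emptyset),(2,\emptyset)\}$.
\end{defi}

The system is finite and computable from the machine. Each $\inc_\delta$ has order at most $7$, so the only unknown $X$ has order at most $8$.

\begin{prop}\label{complete}
If $C_0$ is accepting then $\mathcal P$ has a solution.
\end{prop}
\begin{proof}
Let $H_0=\{g_0\}$ and $H_1=\{\mul_0\,\num n\,g_1\mid n\geq1\}$. Every $g\in H_l$ satisfies $g\approx g_0$ and $\#_l\,g=1$. So $\skp\,g=g$ and $\step_{kl}\,g=g_k\in H_k$. Also $H_1$ is closed under $\mul_0\,\num m$ for $m\geq1$.

For each accepting $C=(q,T_1,T_2)$ we construct $M:\G$ such that $M^i\in H_{\tau_C(i)}$ for every index $i$ with $\tau_C(i)\leq1$. Its free variables will be among $\xi_1,\dots,\xi_n$ and the $\overline{\dec}_{r,j}$ with $j\in T_r$. We use induction on the length of an accepting run. For the final configuration take $\fin$. Otherwise let the run start with $C\to C'$, by an instruction $\delta$ on counter $r$, and let $M'$ be the term for $C'$.

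For a zero test take $M=\zero_\delta M'$. For a decrement that removes $j$ take $M=\dec_{\delta,j}M'$. At any index with $k=\tau_C(i)\leq1$ we have $l=\tau_{C'}(i)\leq1$. The head symbol is interpreted there either as $\step_{kl}$, or as $\skp$ with $k=l$. So $M^i\in H_k$.

For an increment that adds $j$, take $M=\inc_\delta K$ with $K=\lambda\overline{\dec}_{r,j}.M'$. By Proposition~\ref{uniform}, $M'^{\,i}\approx g_0$ and $K^i\langle\skp\rangle\approx g_0$ at every index, so the guards can be dropped. At a state, $M^s=\step^s_\delta M'^{\,s}$. At an index of the other counter, $M^i=M'^{\,i}$. Both are as required. Finally,
\[
M^{(r,J)}=\mul_0\,\bigl(\cnt_1\,M'^{\,(r,J\cup\{j\})}\bigr)\,M'^{\,(r,J\setminus\{j\})}.
\]
If $\tau_C(r,J)=0$, the two indices on the right have targets $1$ and $0$ in $C'$, and the value is $\mul_0\,\num1\,g_0=g_0$. If $\tau_C(r,J)=1$, the numeral is positive and the last term is in $H_1$, so the value is in $H_1$.

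For the term $M$ obtained from $C_0$, the closed term $\lambda\xi_1\dots\xi_n.M$ solves $\mathcal P$.
\end{proof}

For the converse only basic indices are needed.

\begin{defi}
Let $L:\G$ have only symbols and atoms free. It \emph{certifies} $C$ if $L^i\approx g_0$ and $\#_{\tau_C(i)}L^i=1$ for every basic index $i$.
\end{defi}

\begin{prop}\label{onestep}\hfill
\begin{enumerate}
\item If $\fin$ certifies $C$, then $C$ is final.
\item If $\xi K$ certifies $C$, where $\xi:\U$ is a symbol, then $K$ certifies some $C'$ with $C'=C$ or $C\to C'$.
\item If $\inc_\delta K$ certifies $C$, where $\delta$ acts on $r$, then for some $j$ the term $K\,\overline{\dec}_{r,j}$ certifies some $C'$ with $C\to C'$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $C=(q,T_1,T_2)$.

(1) We have $\#_l\,g_k=1$ only if $l=k$. So the index $q_f$ has target $1$, and every $(r,\{j\})$ has target $0$.

(2) We use Fact~\ref{steps} throughout. First, $K^i\approx g_0$ for each basic $i$. If $\xi=\nop$, take $C'=C$. Otherwise $\xi$ belongs to an instruction $\delta$ on a counter $r$. Wherever $\xi^i=\step_{kl}$ we have $\tau_C(i)=k$ and $\#_lK^i=1$. Wherever $\xi^i=\skp$ we have $\#_{\tau_C(i)}K^i=1$.

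The state indices show that $\delta$ starts from $q$. If $\xi=\zero_\delta$, the indices $(r,\{j\})$ show that $T_r=\emptyset$. If $\xi=\dec_{\delta,j}$, the index $(r,\{j\})$ shows that $j\in T_r$. So $\delta$ can be executed, removing $j$ in the second case. The conditions just found on the $K^i$ say that $K$ certifies the resulting configuration.

(3) Since $(\inc_\delta K)^i\approx g_0$, Proposition~\ref{check}(1) gives $K^i\langle\skp\rangle\approx g_0$, and the guards can be dropped. Choose $j\notin T_r$ and put $K'=K\,\overline{\dec}_{r,j}$. Then $K'^{\,i}\approx g_0$ by congruence.

At a state, $(\inc_\delta K)^s=\step^s_\delta K'^{\,s}$. As in (2), $\delta$ starts from $q$. Let $C'$ result from executing it with token $j$; then $\#_{\tau_{C'}(s)}K'^{\,s}=1$. At an index of the other counter, $(\inc_\delta K)^i=K'^{\,i}$ and the target is unchanged. At $i=(r,\{j'\})$ we use Proposition~\ref{count}(3). If $j'\neq j$, the target is unchanged, $K'^{\,i}=K^i\langle\skp\rangle$, and its first claim applies. If $j'=j$, then $\tau_C(i)=0$, so its second claim gives $\#_1(K^i\langle\step_{10}\rangle)=1$. This is what is needed, since $K'^{\,i}=K^i\langle\step_{10}\rangle$ and $\tau_{C'}(i)=1$.
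\end{proof}

\section{Experiments and their properties}\label{exper}

A certifying term need not have one of the forms in Proposition~\ref{onestep}. It may bind its four arguments and use symbols anywhere in its body. To follow a certificate into such a body we need a corresponding notion at base type. From now on $i$ ranges over basic indices. We call $\varepsilon\in\{1,2\}$ the \emph{scenario}.

\begin{defi}
Fix variables $\pp:\N$ and $\cc:\B$. A term $E$ is \emph{admissible} if its free variables are among $\pp$, $\cc$, symbols and atoms. We put $E_{i,\varepsilon}=E^i[A/\pp,B_\varepsilon/\cc]$. An \emph{experiment} is an admissible term of type $o$.
\end{defi}

\begin{prop}\label{basic}
Let $E$ be an experiment.
\begin{enumerate}
\item The trace and end of $E_{i,\varepsilon}$ do not depend on $i$.
\item If the word of $E_{i,\varepsilon}$ has no $\alpha$, then it has no $\gamma$.
\item If the word of some $E_{i,\varepsilon}$ has no $\beta$, then $E_{i',1}=E_{i',2}$ for all $i'$.
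\end{enumerate}
In particular, if one $E_{i,\varepsilon}$ has the empty word, then all of them are the same atom.
\end{prop}
\begin{proof}
Part (1) follows from Propositions~\ref{uniform} and~\ref{trace}. Let $e$ be a fresh atom. For (2), substitute $\lambda x.e$ for $\alpha$. This leaves the normal form unchanged. It also turns $A$ into $\lambda hz.e$, and so removes $\gamma$ from the term.

For (3), by (1) it is enough to treat $i'=i$. Substitute $\lambda x.e$ for $\beta$. This identifies $B_1$ with $B_2$, and so $E_{i,1}$ with $E_{i,2}$. One of these is unchanged and does not end in $e$. Hence the other has no $\beta$ in its word either, and is also unchanged.
\end{proof}

\begin{defi}
A family of word terms $R_{i,\varepsilon}$ \emph{witnesses} a configuration $C$ if, for all $i$ and $\varepsilon$,
\begin{enumerate}
\item the trace of $R_{i,\varepsilon}$ is $\alpha\beta\gamma$;
\item the ends of $R_{i,1}$ and $R_{i,2}$ differ;
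\item the word of $R_{i,\varepsilon}$ has just one $\alpha$ if $\tau_C(i)=0$, and just one $\beta$ if $\tau_C(i)=1$.
\end{enumerate}
An experiment $E$ witnesses $C$ if the family $E_{i,\varepsilon}$ does.
\end{defi}

An atom witnesses nothing. Example~\ref{words} and the definition of $\#_k$ give the following.

\begin{fact}\label{certwit}
If $L$ certifies $C$ and $a,b$ are distinct atoms, then $L\,\pp\,\cc\,a\,b$ witnesses $C$.
\end{fact}

Each index restricts only one letter. The indices share their traces, however, so the two restrictions act together.

\begin{fact}\label{share}
Let $R$ witness $C$, let $E,F$ be experiments, and fix $\varepsilon$. Suppose that for every $i$ the words of $E_{i,\varepsilon}$ and $F_{i,\varepsilon}$ occur as disjoint subsequences of the word of $R_{i,\varepsilon}$. Then at most one of these two words contains $\alpha$, and at most one contains $\beta$.
\end{fact}

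Indeed, a letter common to both at one index is common to both at every index, by Proposition~\ref{basic}(1). There is an index with target $0$, which excludes $\alpha$, and one with target $1$, which excludes $\beta$.

\begin{prop}\label{subst}
Let $E,F$ be experiments and $x:o$ a variable. If $E[F/x]$ witnesses $C$, then $E$ or $F$ witnesses $C$.
\end{prop}
\begin{proof}
If some $E_{i,\varepsilon}$ has the empty word, then all of them are one atom. That atom must be $x$, and then $F$ witnesses $C$.

Otherwise the word of every $E_{i,\varepsilon}$ begins with $\alpha$. Consider a scenario in which $E$ ends in $x$, so that its word is followed by that of $F$. The word of $F$ has no $\alpha$ by Fact~\ref{share}, and hence no $\gamma$. So the word of $E$ contains $\gamma$, and also $\beta$, which comes earlier in the trace. The word of $F$ then has no $\beta$ either, and is empty.

Thus $E$ and $E[F/x]$ have the same words in both scenarios. If $E$ ends in $x$ in either scenario, then all the $F_{i,\varepsilon}$ are one atom. So equal ends for $E$ in the two scenarios would give equal ends for $E[F/x]$. Hence $E$ witnesses $C$.
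\end{proof}

The next proposition expresses the conflict seen in Example~\ref{words}.

\begin{prop}\label{heads}
No experiment of the form $\cc\,E\,F$ or $\pp\,(\lambda x.E)\,F$ witnesses a configuration.
\end{prop}
\begin{proof}
The words of the first begin with $\beta$. The second yields $\alpha\,(E_{i,\varepsilon}[\gamma F_{i,\varepsilon}/x])$. Suppose it is a witness. An index with target $0$ shows that in each scenario the word of $E$ has no $\alpha$, and hence no $\gamma$. As the trace is $\alpha\beta\gamma$, in each scenario $E$ must end in $x$ and its word must contain $\beta$. By Fact~\ref{share} the word of $F$ has no $\beta$. So $F_{i,1}=F_{i,2}$, and the two scenarios have the same end, a contradiction.
\end{proof}

We now come to the central step. If an application of a term equivalent to $g_0$ is a witness, then either an argument already provides a witness, or the term itself is a certificate.

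\begin{prop}\label{apply}
Let $L:\G$ have only symbols and atoms free, with $L^i\approx g_0$ for all $i$. Let $P:\N$, $Q:\B$ and $Y,Z:o$ be admissible, and let $e,e'$ be distinct fresh atoms. If $LPQYZ$ witnesses $C$, then either $L$ certifies $C$, or one of the experiments
\[
E=P\,(\lambda x.e)\,e,\qquad E'=P\,I\,e,\qquad F=Q\,e\,e',\qquad Y,\qquad Z
\]
witnesses $C$.
\end{prop}
\begin{proof}
Apply Proposition~\ref{abridge} at each $i$ and $\varepsilon$. The resulting family $R$ also witnesses $C$. We suppress the subscripts $i,\varepsilon$ and write $P=\lambda hz.uV$ as in that proposition.

The word of $E$ is $u$. If $V$ is an atom other than $z$, then $E$ does not end in $e$, and $R=E$. Otherwise $E$ ends in $e$. Write $uu'$ for the word of $E'$ and $v$ for the word of $F$. When $E$ ends in $e$, the word of $R$ begins with $uv$. It continues with $u'$ if $F$ ends in $e$ or $e'$. If in addition $E'$ ends in $e$, then $R$ continues with $Y$ or $Z$ respectively, and we say that this argument is \emph{reached}. By Proposition~\ref{basic}(1), these alternatives do not depend on $i$, and neither does the emptiness of $u$ or $v$.

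If $E$ ends in $e$ in neither scenario, then $E$ witnesses $C$. So fix a scenario in which it does. There are three cases.

\emph{Case 1: $u$ is empty in this scenario.} Then $E=e$ at all $i,\varepsilon$. So $P^-=P$ and $R=Q\,(PIY)\,(PIZ)$ throughout. This experiment is built from $F$, $E'$, $Y$ and $Z$ by substitutions at type $o$. By Proposition~\ref{subst}, one of those four witnesses $C$.

\emph{Case 2: $v$ is empty in this scenario.} Then $Q$ is the same silent term at all $i,\varepsilon$. According as it is $\pi_1$, $\pi_2$ or a constant function with value $e''$, the family $R$ is that of $E'[Y/e]$, $E'[Z/e]$ or $E[e''/e]$. Again Proposition~\ref{subst} applies.

\emph{Case 3: neither is empty.} We use Proposition~\ref{basic} and Fact~\ref{share} repeatedly. The word $u$ begins with $\alpha$. So $v$ has no $\alpha$, hence no $\gamma$, and is a positive power of $\beta$. So $u$ has no $\beta$. It follows that $E$ is the same in both scenarios, and that $v$ is nonempty in both. Everything said so far therefore holds in both scenarios.

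The word $u$ has no $\gamma$, because it precedes the first $\beta$. An argument that is reached contributes no $\alpha$ and no $\beta$, hence no $\gamma$. It is therefore one and the same atom at all $i,\varepsilon$. But $\gamma$ occurs in $R$. So in both scenarios $F$ ends in $e$ or $e'$, the word of $R$ is $uvu'$, and $u'$ contains $\gamma$. In particular $V$ begins with $h$.

The word $uu'$ of $E'$ is disjoint from $v$, so it has no $\beta$, and $E'$ is the same in both scenarios. The ends of $R$ in the two scenarios differ. This is only possible if $E'$ ends in $e$, and $F$ ends in $e$ in one scenario and in $e'$ in the other.

We have shown that at every $i,\varepsilon$ the terms $Y,Z$ are atoms and
\[
P=\lambda hz.\,uhw\,z,\qquad Q=\lambda xy.\,v\,(\pi_{\varepsilon'}xy)
\]
for some word $w$, where $\varepsilon'$ takes both values as $\varepsilon$ does. Erase all but the first letter of $u$ in $P$, and all but the first letter of $v$ in $Q$. This shows that the word of $L^i\,(\lambda hz.\alpha hw\,z)\,B_{\varepsilon'}YZ$ is a subsequence of the word of $(LPQYZ)_{i,\varepsilon}$. By Proposition~\ref{mono}, the word of $L^iAB_{\varepsilon'}YZ$ therefore has at most one $\alpha$ if $\tau_C(i)=0$, and at most one $\beta$ if $\tau_C(i)=1$. This holds for both values of $\varepsilon'$, and the word does not depend on which atoms $Y,Z$ are. So $\#_{\tau_C(i)}L^i=1$, and $L$ certifies $C$.
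\end{proof}

\section{From solutions to runs}\label{undec}

\begin{defi}
A \emph{body} is a normal form $M:o$ each of whose free variables is a symbol or has type $o$, $o\to o$, $\B$ or $\N$. An \emph{instance} of $M$ is an experiment $M\sigma$, where $\sigma$ fixes symbols and sends every other free variable to $\pp$, to $\cc$ or to a silent term.
\end{defi}

Take an argument of the head of a body and strip its leading abstractions. The variables they bind have types $o$, $o\to o$, $\B$, $\N$ or $\U$. The type $\U$ arises only in the first argument of an $\inc_\delta$. After renaming the variables of type $\U$ to symbols, we therefore have a strictly smaller body.

\begin{prop}\label{sound}
If an instance of a body witnesses $C$, then $C$ is accepting.
\end{prop}
\begin{proof}
We use induction on the size of the body $M$, for all instances $M\sigma$ and all configurations $C$ together.

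\emph{The head of $M$ is not a symbol.} By Proposition~\ref{heads}, $\sigma$ does not send it to $\pp$ or $\cc$. So the head is $d$ or is sent to a silent term. By Fact~\ref{shapes}, $M\sigma$ is then built from atoms and instances of smaller bodies by substitutions at type $o$. For example, if $M=y(\lambda x.M_1)M_2$ and $\sigma(y)=\num n$, we start with $M_2\sigma$ and substitute $n$ times for $x$ in $M_1\sigma$. By Proposition~\ref{subst}, an instance of a smaller body witnesses $C$, and the induction hypothesis applies.

\emph{The head of $M$ is a symbol.} Write $M\sigma=LPQYZ$, where $L$ is $\fin$ or $\xi K$, and $K,P,Q,Y,Z$ are the arguments of the head with $\sigma$ applied. We first reduce to the situation of Proposition~\ref{apply}. If $L=\fin$ we are already there.

Let $L=\xi K$. Put $K_0=K$ if $\xi:\U$, and $K_0=K\langle\nop\rangle$ if $\xi$ is an increment symbol. Consider the experiment $D=\chk\,K_0\,z$, with $z$ fresh. Every interpretation of $\xi$ begins with the same guard. So for suitable terms $W_{i,\varepsilon}$,
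\[
(M\sigma)_{i,\varepsilon}=D_{i,\varepsilon}\bigl[\,D_{i,\varepsilon}[W_{i,\varepsilon}/z]\,/z\bigr].
\]

Suppose that $D$ ends in $z$ in neither scenario. Then $D$ witnesses $C$. It is built by substitutions at type $o$ from $z$ and twelve applications of $K_0$ to silent arguments. Each of these applications is an instance of a smaller body. Proposition~\ref{subst} and the induction hypothesis finish this case.

Suppose instead that $D$ ends in $z$ in some scenario. Its word then occurs twice at the start of the word of $M\sigma$. If it were nonempty it would begin with $\alpha$, which is impossible at an index with target $0$. So $D_{i,\varepsilon}=z$ for all $i,\varepsilon$. That is, $\chk\,(K_0)_{i,\varepsilon}=I$. By Proposition~\ref{uniform},
\[
L_{i,\varepsilon}\approx(K_0)_{i,\varepsilon}\gd g_0=g_0.
\]
Let $K^\circ=K[\lambda hz.d/\pp,\ \lambda xy.d/\cc]$ and $L^\circ=\xi K^\circ$. Then $(L^\circ)^i$ is obtained from $L_{i,\varepsilon}$ by substituting $\lambda x.d$ for $\alpha$ and $\beta$. So $(L^\circ)^i\approx g_0$.

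Replacing $L$ by $L^\circ$ does not change any $(LPQYZ)_{i,\varepsilon}$. To see this, give fresh names to the letters in the four arguments. Since $L_{i,\varepsilon}\approx g_0$, Proposition~\ref{trace} shows that the resulting word contains only fresh letters. Substituting $\lambda x.d$ for $\alpha$ and $\beta$ therefore has no effect on the result. Now restore the names.

Put $L^\circ=\fin$ when $L=\fin$. In every remaining case Proposition~\ref{apply} applies to $L^\circ PQYZ$. Each of the five experiments listed there is an instance of a smaller body, so if one of them witnesses $C$ we are done. Otherwise $L^\circ$ certifies $C$, and we use Proposition~\ref{onestep}. If $L^\circ=\fin$, then $C$ is final. If not, a term $K'$, which is $K^\circ$ or $K^\circ\,\overline{\dec}_{r,j}$, certifies some $C'$ with $C'=C$ or $C\to C'$. By Fact~\ref{certwit}, $K'\,\pp\,\cc\,a\,b$ witnesses $C'$. This experiment is an instance of a smaller body, obtained from the first argument of the head of $M$. So $C'$ is accepting, and hence so is $C$.
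\end{proof}

\begin{thm}\label{main}
The system $\mathcal P$ has a solution if and only if $C_0$ is accepting. Consequently, higher-order matching modulo $\beta\eta$ is undecidable, even with one base type and one unknown of order at most $8$.
\end{thm}
\begin{proof}
One direction is Proposition~\ref{complete}. Let $t$ be a solution for $X$, possibly containing free variables and arbitrary constants. Replace each free variable, and each constant other than $d$, by the term $\lambda\overline x.d$ of the same type. The equations still hold, so we may assume that $t$ is closed and has no constant but $d$.

Put $L=t\,\xi_1\dots\xi_n$. The interpretations of $\xi_1,\dots,\xi_n$ at $(r,J)$ do not depend on $J$, and $\tau_{C_0}(r,J)=0$ for all $J$. So the equations, with Proposition~\ref{check}(2), say that $L$ certifies $C_0$. By Fact~\ref{certwit}, $L\,\pp\,\cc\,a\,b$ witnesses $C_0$. Its normal form is a body and is an instance of itself. By Proposition~\ref{sound}, $C_0$ is accepting. Undecidability now follows from Fact~\ref{minsky}.
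\end{proof}

\begin{rem}
The constant $d$ is inessential. Turn it into a variable, pass it to $X$ as an extra first argument, and abstract it on both sides of each equation. This gives an equivalent problem without constants, of the same order.
\end{rem}

\section{Conclusion}

Theorem~\ref{main} rules out any computable bound on the size of a smallest solution. Such a bound is the final theorem of \cite[Section 9]{Sti}. It is derived by \emph{unfolding}, which copies a variable occurrence, together with the abstractions at the top of its arguments, down to a place where one of the variables bound there is used. Our proof does not depend on locating an error in that derivation. Still, $g_0$ and $g_1$ show what can go wrong.

\begin{exa}\label{gap}
Let $f:o\to o$ and $a,b:o$ be constants. The equations
\[
X\,g_0\,(\lambda hz.f(hz))\,\pi_1\,a\,b=fa,\qquad
X\,g_1\,\num1\,(\lambda uv.fu)\,a\,b=fa
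\]
are solved by the identity, whose normal form is
\[
\lambda ypca'b'.\;y\,(\lambda hz.\,p\,(\lambda w.hw)\,z)\,(\lambda uv.cuv)\,a'\,b'.
\]
In the terminology of \cite{Sti}, the constant $f$ is matched at the stage of the tile $p$ in the first play and at that of $c$ in the second. Both plays finish at $a'$. No tile in the family of the top tile $y$ is x-special, so $y$ is unfoldable at its first dependent $h$. Up to subterms that do not affect the calculation below, the result is
\[
\lambda ypca'b'.\;y\,\bigl(\lambda hz.\,p\,(\lambda w.\,y\,(\lambda h'z'.h'w)\,c\,a'\,b')\,z\bigr)\,Q\,a'\,b'.
\]
Here $Q=\lambda uv.d$ if the second argument of $y$ is moved to the copy, and $Q=c$ if it is also kept in place. The left side of the second equation becomes $fd$ or $f(fa)$, respectively, so the term is no longer a solution. The variable $z$ still belongs to the outer call of $y$, which has not seen the answer that $c$ gave to the inner call.
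\end{exa}

The positive results at orders up to $4$ and for atomic right sides are unaffected. So is decidability when solutions must be built from a fixed finite set of variables and constants \cite{Sti2}: the solutions in Proposition~\ref{complete} keep a separate variable in scope for every token on a counter.

Our reduction says nothing about orders $5$, $6$ and $7$. Since Example~\ref{gap} has order $5$, we regard these cases as open. The proof given here has not been checked by machine, and a formalisation alongside that of \cite{Dud} would be worthwhile.

\end{document}
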